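\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,url}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{question}[theorem]{\indent\sc Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\pagestyle{plain}

\title{A gluing construction of Brody curves on Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct entire curves with bounded derivative on Calabi--Yau manifolds near a type II degeneration.
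They are glued from infinitely many rational curves which lie alternately in the two components of the central fiber.
For every $n\geq 3$, we obtain a non-empty open set of smooth hypersurfaces of degree $n+2$ in $\PP^{n+1}$ in which every point lies on a Brody curve and any two points are joined by a finite chain of Brody curves.
Thus a transcendental form of Lang's conjecture on coverings by complex tori holds for an open set of quintic threefolds, although the algebraic form is expected to fail for them.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that Calabi--Yau hypersurfaces near a suitable degeneration are covered by holomorphic curves of the same growth as elliptic curves.
Our main result is the following:

\begin{theorem}\label{thm:main}
Let $n\geq 3$, and let $G_+$, $G_-$, $F_0$ be general forms on $\PP^{n+1}$ of degrees $3$, $n-1$, $n+2$.
There exists an integer $N$ such that, for every $(t,F)$ sufficiently close to $(0,F_0)$ with $t\neq 0$, the smooth Calabi--Yau hypersurface $X=\{G_+G_-=tF\}$ has the following properties: \\
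$(i)$ Every point of $X$ lies on a Brody cylinder. \\
$(ii)$ Any two points of $X$ are joined by a chain of at most $N$ Brody cylinders. \\
$(iii)$ Every point of $X$ which is not on a rational curve lies on a Brody cylinder which is not contained in any algebraic curve.
\end{theorem}

Here ``general'' refers to a non-empty Zariski open set.
A \emph{Brody curve} is a non-constant holomorphic map $\C\to X$ with bounded derivative.
By a \emph{Brody cylinder} we mean a non-constant holomorphic map $\varphi\colon\C^*\to X$ for which $|z\varphi'(z)|$ is bounded, or the image of such a map.
Then $\varphi\circ\exp$ is a Brody curve with the same image, and the Nevanlinna characteristic of $\varphi$ is $O((\log r)^2)$.
The basic example is the covering $\C^*\to\C^*/\lambda^{\mathbb Z}$ of an elliptic curve.
Since $X$ is not uniruled, $(iii)$ applies to almost every point.

\begin{corollary}\label{cor:main}
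For every $n\geq 3$, the space of smooth hypersurfaces of degree $n+2$ in $\PP^{n+1}$ has a non-empty Euclidean open subset each of whose members is covered, and chain connected, by Brody curves.
In particular this holds for an open set of quintic threefolds.
\end{corollary}

The motivation is a conjecture of Lang \cite{La}, in the form discussed in \cite{V2}: a projective manifold which is not of general type should be swept out by rational images of abelian varieties.
Projective K3 surfaces are indeed covered by elliptic curves \cite{MM}.
Voisin \cite{V2} proved, however, that a very general Calabi--Yau hypersurface is not swept out by abelian varieties of dimension at least two, and that for quintic threefolds Lang's conjecture contradicts Clemens' conjecture on rational curves.
Theorem \ref{thm:main} says that, on an open set of moduli, the covering exists once we give up the periodicity of an elliptic curve and keep its bound on the derivative.

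That bound is the main content of the theorem.
Property $(ii)$ implies that the Kobayashi pseudodistance vanishes, but an abundance of entire curves does not in general give Brody curves through a given point.
Brody's lemma \cite{Br} moves the base point, and Winkelmann \cite{W} found a projective threefold which is covered by entire curves while all its Brody curves lie in one divisor.
By \cite{O1} and \cite{Br} every Calabi--Yau manifold contains some Brody curve, and the Oka property is known for K3 surfaces \cite{O2} and for several Calabi--Yau manifolds fibered by tori \cite{XZ}, \cite{ADGWX}.
These results do not locate Brody curves.

Our starting point is the gluing construction of Koike and Uehara \cite{KU}.
They patch two rational surfaces along a neck, which is flat by Arnol'd's theorem \cite{A}, and obtain K3 surfaces near a type II degeneration \cite[\S 7.3]{KU}.
The neck is an open set foliated by Brody curves, even when the surface contains no compact curve (see also \cite{KU2}, \cite{Le}).
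For the hypersurfaces above, the double locus is simply connected and its normal bundles are ample, so this flat model is not available.
We will instead construct curves which cross the neck infinitely often.

The setting of the construction is as follows.
Let $Z$ be a projective manifold of dimension $n+1$, and $G_\pm$ sections of line bundles $L_\pm$ on $Z$.
Assume that $Y_\pm:=\{G_\pm=0\}$ are smooth and connected, and meet transversally along $D\neq\emptyset$.
Let $F_0$ be a section of $L_+\otimes L_-$ which cuts out a smooth reduced divisor $\Gamma$ on $D$.
For $s=(t,F)\in\C\times H^0(Z,L_+\otimes L_-)$ put
\[
X_s:=\{G_+G_-=tF\},\qquad s_0:=(0,F_0).
\]

\begin{definition}
A \emph{bridge} in $Y_\pm$ is a smooth rational curve $C\subset Y_\pm$ transversal to $D$, together with two distinct points of $C\cap D$, its \emph{ends}, such that all the other points of $C\cap D$, its \emph{inner points}, belong to $\Gamma$.
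The ends are allowed to lie on $\Gamma$.
Let $N'_C\subset N_{C/Y_\pm}$ be the subsheaf of sections whose value at each inner point $r$ lies in $T_r\Gamma\subset T_rD\cong N_{C/Y_\pm}|_r$.
The bridge is \emph{free} if $N'_C$ is a trivial vector bundle.
\end{definition}

\begin{theorem}\label{thm:gluing}
Assume the following: \\
$(a)$ Every point of $D$ is an end of a free bridge in $Y_+$, and of two free bridges in $Y_-$ which are different as curves. \\
$(b)$ Every point of $Y_+\setminus D$ lies on a free bridge. \\
$(c)$ Every point $y\in Y_-\setminus D$ lies on $n$ free bridges whose tangent lines span $T_yY_-$. \\
Then, for all $s$ near $s_0$ with $t\neq 0$, $X_s$ is smooth and has the properties $(i)$, $(ii)$, $(iii)$ of Theorem \ref{thm:main}, with $N$ independent of $s$.
\end{theorem}

\begin{theorem}\label{thm:bridges}
Let $Z=\PP^{n+1}$ with $n\geq 3$.
General forms $G_+$, $G_-$, $F_0$ of degrees $3$, $n-1$, $n+2$ satisfy $(a)$, $(b)$, and $(c)$.
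\end{theorem}

By $(a)$, the central fiber $Y_+\cup Y_-$ contains infinite chains of bridges.
We cannot expect to smooth a prescribed chain for a fixed $t\neq0$, because the error made at one node displaces all later bridges, possibly at an exponential rate.
So we choose each bridge only after the preceding nodes have been smoothed.
The influence of a new bridge on the earlier ones decays exponentially, and the process converges.

Several ingredients have predecessors.
Curves like our bridges were used by Voisin \cite{V1} to construct $K$-correspondences.
The smoothing of finitely many nodes across a double locus is familiar from degeneration formulas \cite{Li}.
Infinitely many rational curves have been glued into transcendental curves in \cite{Go}, \cite{MT}, \cite{CW}, where the rational curves move freely in the target manifold itself.
The step-by-step choice among finitely many local maps is modeled on the covering property of blenders \cite{BD}.

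Our method is perturbative, and it leaves the following open.

\begin{question}
Is every smooth Calabi--Yau hypersurface covered by Brody curves?
Does it contain a Brody curve which is dense in the Euclidean topology?
\end{question}

In \S 2 we prepare the local pieces of the curves.
In \S 3 we glue them and prove Theorem \ref{thm:gluing}.
Theorem \ref{thm:bridges} is proved in \S 4, and Theorem \ref{thm:main} and Corollary \ref{cor:main} are deduced in \S 5.

\section{Construction of the local pieces}

Products of Banach spaces carry the maximum norm.
We use the implicit function theorem in the following form.
Suppose that a holomorphic equation $\mathcal E(q,\sigma,s)=0$ in Banach spaces has, for $s=s_0$, a holomorphic solution $q^0(\sigma)$ along which $\partial_q\mathcal E$ is invertible.
Let $K$ be a compact set of values of $\sigma$.
Then, for some $\delta>0$, $q^0$ extends to a holomorphic solution $q(\sigma,s)$ for ${\rm dist}(\sigma,K)\leq\delta$ and $s$ near $s_0$, and
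\begin{equation}\label{eq:ift}
q-q^0\to0,\qquad \partial_\sigma(q-q^0)\to 0\qquad\text{uniformly as } s\to s_0.
\end{equation}
Indeed, the local solutions agree by uniqueness and are bounded near the compact set $K\times\{s_0\}$, so \eqref{eq:ift} follows from the Cauchy estimates.

\subsection{Necks}

Fix finitely many charts $(u_+,u_-,w)\in\C^2\times\C^{n-1}$ of $Z$, defined near the closed polydisc of radius $4$, such that $u_\pm$ is $G_\mp$ in a local frame and the sets $\{u_+=u_-=0,\ |w|<1\}$ cover $D$.
Thus $(u_\pm,w)$ are coordinates on $Y_\pm$, and $X_s$ is defined by
\[
P_s:=u_+u_--tF.
\]
At a singular point of $X_s$ with $t\neq0$ we would have $u_\pm=O(t)$, $F=O(t)$, and $\partial_wF=0$.
As $\Gamma$ is smooth and reduced, it follows that $X_s$ is smooth for $s$ near $s_0$ with $t\neq 0$.

Let $\cA$ be the Banach algebra of absolutely convergent power series on the closed unit disc.
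We also use the corresponding algebras on the closed bidisc and, with Laurent series, on closed annuli and circles.
A \emph{half-neck} consists of one of our charts, a sign $\pm$, and a pair $d=(U,a)\in\cA\times\cA^{n-1}$ of norm less than $1$ such that $a(0)=0$ and $U$ has no zero on the closed disc.
By Wiener's lemma $U$ is invertible in $\cA$.
Together with a \emph{center} $c\in\C^{n-1}$, $|c|<2$, it defines a disc in $Y_\pm$ transversal to $D$:
\begin{equation}\label{eq:disc}
u_\pm=\zeta U(\zeta),\qquad w=c+a(\zeta)\qquad(|\zeta|\leq1).
\end{equation}

\begin{lemma}\label{lem:neck}
Let $d_\pm=(U_\pm,a_\pm)$ be half-necks of signs $\pm$ in the same chart.
There are $\mu\in\C$ and $b_\pm\in\cA$, holomorphic in $(c,d_+,d_-,s)$ near $s=s_0$ and zero for $s=s_0$, such that the map $\Phi(\zeta_+,\zeta_-)$ given by
\[
u_\pm=\zeta_\pm U_\pm(\zeta_\pm)+b_\pm(\zeta_\mp),\qquad w=c+a_+(\zeta_+)+a_-(\zeta_-)
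\]
satisfies $P_s\circ\Phi=(\zeta_+\zeta_--\mu)\,Q$, where $Q$ has no zero on the closed bidisc.
\end{lemma}

\begin{proof}
For $|\mu|<1$, write an absolutely convergent series $H(\zeta_+,\zeta_-)$ as
\[
H=R_\mu H+(\zeta_+\zeta_--\mu)\,Q_\mu H,
\]
where $R_\mu H\in\C\oplus\zeta_+\cA\oplus\zeta_-\cA$ is obtained by substituting $\mu$ for $\zeta_+\zeta_-$.
Testing on monomials shows that $R_\mu$ and $Q_\mu$ have norms at most $1$ and $(1-|\mu|)^{-1}$, and are holomorphic in $\mu$.
We solve $R_\mu(P_s\circ\Phi)=0$.
For $s=s_0$ it has the solution $\mu=0$, $b_\pm=0$, and there its derivative is
\[
(\dot\mu,\dot b_+,\dot b_-)\mapsto \dot\mu\,R_0(U_+U_-)+\zeta_+U_+\dot b_-(\zeta_+)+\zeta_-U_-\dot b_+(\zeta_-).
\]
The constant term is $\dot\mu\,U_+(0)U_-(0)$ and $U_\pm$ are invertible, so this is an isomorphism.
Finally, $Q=Q_\mu(P_s\circ\Phi)$ is close to $U_+U_-$.
\end{proof}

We call the restriction of $\Phi$ to $\{\zeta_+\zeta_-=\mu\}$ the \emph{neck} with data $(c,d_+,d_-)$.
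It takes values in $X_s$.
Its domain is an annulus if $\mu\neq0$, and a union of two discs if $\mu=0$.
The latter case may occur near $\Gamma$ even when $t\neq 0$.

\subsection{Deformation of a bridge}

To treat the inner points, consider
\[
M_{\pm,s}:=\{(x,\theta)\mid x\in Z,\ \theta\in L_\pm|_x,\ G_\pm(x)=t\theta,\ \theta\,G_\mp(x)=F(x)\}.
\]
The projection to $Z$ maps $M_{\pm,s}$ to $X_s$, isomorphically over $\{G_\mp\neq0\}$.
Along $M_{\pm,s_0}$ the two equations have independent differentials in $(x,\theta)$, because $dG_+$, $dG_-$, $dF_0$ are independent along $\Gamma$.
Hence the total space of the $M_{\pm,s}$ is a submersion over the parameter space near $M_{\pm,s_0}$.

Let $f\colon\PP^1\to C\subset Y_\pm$ parametrize a free bridge with ends $f(0)$ and $f(\infty)$.
Over $\C^*$ it lifts to a map $\hat f$ into $M_{\pm,s_0}$, with $\theta=F_0/G_\mp$.
Let $T_f$ be the vector bundle on $\PP^1$ which is $\hat f^*TM_{\pm,s_0}$ over $\C^*$ and $f^*T_{Y_\pm}(-\log D)$ near $0$ and $\infty$.
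The formula $d\theta=(dF_0-\theta\,dG_\mp)/G_\mp$ shows that, near an inner point $r$, a section of $f^*T_{Y_\pm}$ belongs to $T_f$ exactly when its value at $r$ lies in $T_r\Gamma+T_rC$.
Therefore we have an exact sequence
\[
0\to\cO_{\PP^1}\cdot z\partial_z\to T_f\to N'_C\to0,
\]
and $T_f$ is trivial.
Fix a global frame of $T_f$.

Choose a chart at each end, with the end lying in $\{|w|<2\}$.
For small $\rho>0$, the discs $f(\rho\zeta)$ and $f(1/(\rho\zeta))$ have the form \eqref{eq:disc}.
Put $A:=\{\rho\leq|z|\leq1/\rho\}$.
There is a holomorphic map
\[
\Theta(z,v,s)\in M_{\pm,s}\qquad(z\text{ near }A,\ v\in\C^n\text{ near }0,\ s\text{ near }s_0)
\]
such that $\Theta(z,0,s_0)=\hat f(z)$ and $\partial_v\Theta(z,0,s_0)$ is the fixed frame.
To obtain it, take a Stein neighborhood \cite{Siu} of the graph of $\hat f$ in the product of $\C^*$ with the total space.
By Cartan's Theorem B, the frame extends to vector fields which preserve $z$ and $s$, and the coordinate vector fields of $s$ lift to vector fields which preserve $z$.
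Then compose their flows.

We describe a deformation of $f$ by data $q=(c,d,\psi,c',d')$.
Here $(c,d)$ and $(c',d')$ are centers and half-necks at the two ends, and $\psi$ is a small $\C^n$-valued absolutely convergent Laurent series on $A$.
Let $\varphi\colon A\to X_s$ be the projection of $\Theta(z,\psi(z),s)$.
Suppose that at the two ends we are also given half-necks $e$ and $e'$ of the opposite sign, which we call \emph{outer}.
The \emph{matching equations} require that, for $|\zeta|=1$,
\begin{itemize}
\item $\varphi(\rho\zeta)$ is the value at $\zeta_\pm=\zeta$, $\zeta_\mp=\mu/\zeta$ of the neck determined by $c,d,e$;
\item $\varphi(1/(\rho\zeta))$ is the corresponding value of the neck determined by $c',d',e'$.
\end{itemize}
Near these two circles $X_s$ is a graph over the coordinates $(u_\pm,w)$, so it suffices to equate these $n$ coordinates.
We thus have $2n$ holomorphic equations with values in the algebra of the circle.
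For $s=s_0$ they do not involve $e$ and $e'$, and their solutions near $f$ are bridges.

\begin{lemma}\label{lem:lin}
At $s=s_0$ and at the data of $f$, the derivative of the matching equations with respect to $q$ is surjective, and its kernel is $H^0(\PP^1,T_f)\cong\C^n$.
\end{lemma}

\begin{proof}
A variation of $(c,d)$ is a section $(\dot U/U)\,u_\pm\partial_{u_\pm}+(\dot c+\dot a)\,\partial_w$ of $T_f$.
In the fixed frame, it is an arbitrary absolutely convergent series $\psi_0$ on $\{|z|\leq\rho\}$.
In the same way a variation of $(c',d')$ is a series $\psi_\infty$ on $\{|z|\geq1/\rho\}\cup\{\infty\}$.
In this frame the derivative is
\[
(\psi_0,\dot\psi,\psi_\infty)\mapsto\bigl((\dot\psi-\psi_0)|_{|z|=\rho},\ (\dot\psi-\psi_\infty)|_{|z|=1/\rho}\bigr).
\]
By comparing Laurent coefficients, this map is onto and its kernel consists of the constants.
\end{proof}

\subsection{Four kinds of pieces}

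We now add equations, depending on an \emph{input} $\xi$, which make the derivative invertible.
Recall that evaluation at any point of $\PP^1$ is an isomorphism on $H^0(\PP^1,T_f)$.

\smallskip
{\bf(A)} Take a free bridge.
Keep $U(0)$ fixed and require $c=\xi$.
The variation of $(U(0),c)$ amounts to the evaluation at $0$, so the derivative is invertible.
We call the end $f(0)$ the \emph{entrance} and the end $f(\infty)$ the \emph{exit}.

\smallskip
The other three kinds are called \emph{initial}, and all their ends are exits.
Near a point $y\in Y_\pm\setminus D$, we fix $n$ functions on $Z$ which are coordinates on $X_s$ for all $s$ near $s_0$, and we specify points of $X_s$ by them.

\smallskip
{\bf(B)} For $y\in Y_+\setminus D$, take a free bridge with $f(1)=y$.
The input is a point $x$ near $y$, and we require $\varphi(1)=x$.

\smallskip
{\bf(C)} For $y\in Y_-\setminus D$, take free bridges $f_1,\dots,f_n$ with $f_j(1)=y$ and with $f_j'(1)$ linearly independent.
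The input is a pair $(x,x')$ of points near $y$.
We add unknowns $z_1,\dots,z_n$ near $1$ and require
\[
\varphi_1(1)=x,\qquad\varphi_{j+1}(1)=\varphi_j(z_j)\quad(1\leq j<n),\qquad\varphi_n(z_n)=x'.
\]
These are $n^2+n$ equations, and on the kernel given by Lemma \ref{lem:lin} there are $n^2+n$ unknowns.
A solution of the linearized homogeneous system satisfies $\sum\dot z_jf_j'(1)=0$, and hence vanishes.

\smallskip
{\bf(D)} For $p\in D$, take a free bridge in $Y_-$ with $f(0)=p$.
Keep $U(0)$ fixed, add an unknown $(\zeta_+^0,\zeta_-^0)$ near $0$, and require
\[
\Phi(\zeta_+^0,\zeta_-^0)=(u,\xi),
\]
where $\Phi$ is the map of Lemma \ref{lem:neck} at the end $f(0)$ and $u\in\C^2$ is near $0$.
In this case we count $u$ as a part of the small parameter: ``$s=s_0$'' includes $u=0$, and ``$s\to s_0$'' includes $u\to0$.
For $s=s_0$ the solution is $\zeta^0_\pm=0$, $c=\xi$.
The derivative is invertible for all outer half-necks, by (A) and because $U_\pm(0)\neq0$.
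If the point $(u,\xi)$ belongs to $X_s$, then $\zeta_+^0\zeta_-^0=\mu$ by Lemma \ref{lem:neck}, so the neck passes through this point.

\smallskip
In each case we obtain for $s=s_0$ a non-degenerate solution $q^0(\xi)$, independent of the outer half-necks, for $\xi$ in a small closed ball $V$.
We choose the charts at the exits, and shrink $V$, so that the centers of all exits of $q^0(\xi)$ lie in $\{|w|<1\}$ for all $\xi\in V$.
We call all these choices together a \emph{piece}.
For any compact set of outer half-necks, the solution extends to $s$ near $s_0$ and satisfies \eqref{eq:ift}.
Note that $V$ does not depend on this compact set.

\section{Construction of the curves and Proof of Theorem \ref{thm:gluing}}

\subsection{Infinite chains of pieces}

By $(a)$ and compactness, we can fix finitely many pieces of kind (A) and a number $\delta>0$ with the following property.
For every chart, every sign, and every $c$ with $|c|\leq1$, one of these pieces has this sign, has its entrance in this chart, and its ball $V$ contains the $\delta$-neighborhood of $c$.
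We take the pieces of sign $-$ in pairs with a common ball $V$, such that the two bridges with input $\xi$ are different curves for every $\xi\in V$.

Fix also one initial piece.
To each of its exits we will attach an infinite sequence of pieces of kind (A) with alternating signs, which we call an \emph{arm}.
The input of each piece in an arm is the center of the preceding exit, and at each junction the half-neck of either piece serves as the outer half-neck of the other.
Thus the two pieces share one neck.

Let $q_0$ be the data of the initial piece, and let $q_k$ ($k\geq1$) be the collection of the data of the $k$-th pieces of all arms.
Write $\gamma(q_k)$ for the centers of the exits of $q_k$.
The conditions to be satisfied have the form
\begin{equation}\label{eq:system}
\begin{aligned}
q_0&=q^0_0(\xi)+E_0(q_1),\\
q_k&=q_k^0(\gamma(q_{k-1}))+E_k(q_{k-1},q_{k+1})\qquad(k\geq1),
\end{aligned}
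\end{equation}
where $q_k^0$ is the solution for $s=s_0$ of the pieces chosen at level $k$, and $E_k$ is the correction for $s\neq s_0$.

Let $K$ be the compact set of all half-necks which occur in the solutions $q^0$ of our finitely many pieces.
Let $L\geq1$ be a Lipschitz constant for these solutions, and put $\Lambda:=4L$.
After shrinking $\delta$, the corrections are defined whenever the inputs lie in the balls $V$ and the outer half-necks are within $\delta$ of $K$.
By \eqref{eq:ift}, they and their first derivatives are bounded by a number $\ve$ which tends to $0$ as $s\to s_0$.
We assume that
\[
4\Lambda\ve<\min\{\delta,1\}.
\]

\begin{proposition}\label{prop:chain}
For every input $\xi$ of the initial piece, the arms can be chosen so that \eqref{eq:system} has a solution with $|q_k-\bar q_k|\leq4\Lambda\ve$ for all $k$, where $\bar q_k$ is a value of $q_k^0$.
The pieces and the values $\bar q_k$ are chosen successively, and at a step of sign $-$ either member of a pair may be used.
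\end{proposition}

\begin{proof}
Let $(S_m)$ be the system of the equations \eqref{eq:system} for $0\leq k\leq m$, with the term $E_m$ deleted from the last one.
It has the solution $q_0^{(0)}:=\bar q_0:=q_0^0(\xi)$ for $m=0$.

Suppose that the pieces up to level $m$ and a solution $q^{(m)}$ of $(S_m)$ have been found.
As $q_m^{(m)}$ is a value of $q_m^0$, the centers $\gamma(q_m^{(m)})$ lie in $\{|w|<1\}$.
Choose pieces at level $m+1$ whose balls contain the $\delta$-neighborhoods of these centers, and put
\[
q^{(m)}_{m+1}:=\bar q_{m+1}:=q^0_{m+1}(\gamma(q^{(m)}_m)).
\]
We claim that $(S_{m+1})$ has a solution $q^{(m+1)}$ in the set $\mathcal B$ defined by
\begin{equation}\label{eq:ball}
|q_k-q_k^{(m)}|\leq2\ve\Lambda^{k-m}\qquad(0\leq k\leq m+1).
\end{equation}
Assume this for the earlier steps.
Summing geometric series, we find that each $q\in\mathcal B$ satisfies
\[
|q_k-\bar q_k|\leq4\Lambda\ve<\delta\quad(k\leq m+1),\qquad |q_k-q_k^{(k)}|\leq4\ve<\delta\quad(k\leq m).
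\]
Hence the right hand sides of $(S_{m+1})$ define a map $T$ on the convex set $\mathcal B$.
For the norm $\|q\|:=\max_k\Lambda^{m-k}|q_k|$, the set $\mathcal B$ is the ball of radius $2\ve$ around $q^{(m)}$, and $T$ has Lipschitz constant at most $L/\Lambda+\ve\Lambda\leq1/2$.
The center $q^{(m)}$ satisfies all equations of $(S_{m+1})$ except the one with $k=m$, where the error is at most $\ve$.
So $T$ is a contraction of $\mathcal B$ into itself, which proves the claim.

By \eqref{eq:ball}, $q_k^{(m)}$ converges for each $k$ as $m\to\infty$.
The limit solves \eqref{eq:system}.
\end{proof}

\subsection{The resulting curves}

Consider one bridge of the initial piece together with its two arms, and number these pieces consecutively by $k\in\mathbb Z$.
Their annuli and necks glue along the boundary circles to a connected curve $\Sigma$, with a node at each neck where $\mu=0$.
By the matching equations we obtain a continuous map $\varphi\colon\Sigma\to X_s$, which is holomorphic by Morera's theorem.
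For $s$ near $s_0$ it is non-constant on every irreducible component.

Up to inversion, the coordinates of adjacent annuli and necks differ by constant factors, and the moduli of the annuli are bounded below.
So each irreducible component of $\Sigma$ is $\C^*$, $\C$, or $\PP^1$, according as it is infinite in two, one, or no directions.
The gluing circles are of the form $\{|z|={\rm const}\}$.

\begin{lemma}\label{lem:brody}
For $s$ near $s_0$, $|z\varphi'(z)|$ is bounded on each component of $\Sigma$.
The image of each component is a Brody cylinder.
\end{lemma}

\begin{proof}
The annuli and the maps $\Phi$ defined for $s=s_0$ by the data $\bar q_k$ belong to a fixed compact, hence equicontinuous, family.
The actual annuli and necks differ from them by a quantity which tends to $0$ as $s\to s_0$, uniformly in $k$.
On a neck, the functions $\zeta_\pm$ are $1$-Lipschitz for the metric $|dz/z|$.
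Therefore all discs of some fixed radius in this metric are mapped into members of a fixed finite cover of $Z$ by relatively compact coordinate balls.
The Cauchy estimate gives the bound.
If the component is $\C$ or $\PP^1$, compose $\varphi$ with $z+1/z$ or with a general rational function of degree two, respectively.
These map $\C^*$ onto the component and preserve the boundedness.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gluing}}

$(i)$ Each $y\in Y_+\cup Y_-$ determines an initial piece of kind (B), (C), or (D).
By Proposition \ref{prop:chain} and Lemma \ref{lem:brody}, $y$ has a neighborhood $O_y$ in $Z$ such that, for $s$ near $s_0$, every point of $X_s\cap O_y$ lies on a Brody cylinder.
Finitely many $O_y$ cover $Y_+\cup Y_-$, and hence cover $X_s$ for $s$ near $s_0$.

\smallskip
$(ii)$ The curve $\Sigma$ through a point $x$ which we have just used contains a piece of sign $-$ at level $0$ or $1$.
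The boundary circles of this piece stay at distance at least $\eta_0$ from $Y_+$, with $\eta_0>0$ independent of $x$ and $s$.
So $x$ is joined by at most two Brody cylinders to a point of
\[
X_s':=\{x'\in X_s\mid{\rm dist}(x',Y_+)\geq\eta_0\}.
\]
Take a connected compact subset of $Y_-\setminus D$ containing $X'_{s_0}$, and cover it by finitely many $O_y$ with $y$ in this subset.
For $s$ near $s_0$ these sets cover $X_s'$, and two of them which meet on $Y_-\setminus D$ also meet on $X_s$.
By the definition of the pieces (C), any two points of $X_s\cap O_y$ are joined by $n$ Brody cylinders.
This proves $(ii)$.

\smallskip
$(iii)$ Let $C_k$ be the bridge given by $\bar q_k$, and $S_k\subset C_k\setminus D$ the image of its circle $\{|z|=\rho\}$.
These circles range over a compact family, and the two bridges of a pair meet in a finite set.
Hence there is $\eta>0$ with the following two properties.
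Each of the circles has distance more than $\eta$ from the component $Y_\pm$ of the opposite sign.
Moreover, none of the circles lies in the $\eta$-neighborhoods of both bridges of a pair with a common input.

Assign to the integers $m\geq1$ distinct levels $k(m)>m$ of sign $-$ in one arm.
Using the freedom in Proposition \ref{prop:chain}, we arrange that
\begin{equation}\label{eq:aperiodic}
S_{k(m)-m}\ \text{is not contained in the $\eta$-neighborhood of}\ C_{k(m)}.
\end{equation}
Cut $\Sigma$ along the sets $\{|\zeta_+|=|\zeta_-|\}$ of the necks into closed parts $\Sigma_k$, and let $\sigma_k\subset\Sigma_k$ be the circle $\{|z|=\rho\}$ of the $k$-th piece.
We may assume that the neighborhoods in $(i)$ were taken so small that $\varphi(\Sigma_k)$ is within $\eta/3$ of $C_k$, and that $\varphi(\sigma_k)$ has Hausdorff distance less than $\eta/3$ from $S_k$.

Let $x$ lie on no rational curve, and suppose that the image of a component of $\Sigma$ through $x$ lies in an irreducible algebraic curve.
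This curve is not rational and receives a non-constant map from $\C$, so its normalization is an elliptic curve.
Its invariant form pulls back to $g(z)\,dz/z$ with $g$ holomorphic on $\C^*$.
By Lemma \ref{lem:brody} the characteristic function is $O((\log r)^2)$, and so the same holds for the flat metric of the elliptic curve.
By Parseval's formula $g$ is a non-zero constant.
Hence the component is $\Sigma=\C^*$, and $\varphi(\lambda z)=\varphi(z)$ for some $\lambda$ with $|\lambda|\neq1$.

The circle $\lambda\sigma_k$ lies in a part $\Sigma_{j(k)}$, which has the same sign as $\Sigma_k$ by the choice of $\eta$.
So $j(k+1)-j(k)$ is positive and odd.
If it were at least $3$, the circles $\lambda^{-1}\sigma_{j(k)+1}$ and $\lambda^{-1}\sigma_{j(k)+2}$ would lie, in this order, between $\sigma_k$ and $\sigma_{k+1}$.
By their signs the first would be in $\Sigma_{k+1}$ and the second in $\Sigma_k$, which is impossible.
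Thus $j(k)=k+m$ for a constant $m$, and $m\geq1$ after replacing $\lambda$ by a suitable positive or negative power.
Then every $S_k$ is within $2\eta/3$ of $C_{k+m}$, contrary to \eqref{eq:aperiodic}.
\qed

\section{Free bridges on hypersurfaces and Proof of Theorem \ref{thm:bridges}}

Now $Y_+$ and $Y_-$ are hypersurfaces of degrees $3$ and $n-1$ in $\PP^{n+1}$, and we write $F$ for $F_0$.
The divisor $D$ is anticanonical in both.
A bridge $C$ in $Y=Y_\pm$ therefore has $m:=\deg N_{C/Y}$ inner points $r_1,\dots,r_m$, and $\deg N'_C=0$.
If $y\in C$ is not an inner point, it follows that $C$ is free if and only if $H^0(N_C'(-y))=0$, that is, if and only if the map
\begin{equation}\label{eq:free}
H^0(C,N_{C/Y}(-y))\to\C^m,\qquad\nu\mapsto\bigl(dF(\nu(r_j))\bigr)_j
\end{equation}
is injective.
Here $\nu(r_j)$ is regarded as an element of $T_{r_j}D$.
Suppose that the deformations of $C$ through $y$ form a smooth family of dimension $m$.
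Then freeness means that $C$ is a non-degenerate solution of $F(r_1)=\dots=F(r_m)=0$ on this family.

We denote by $h_W(j)$ the Hilbert function of a projective variety $W$.
If $W$ is irreducible of dimension $m$, then $h_W(j)\geq\binom{m+j}{j}$.
If $W$ is an irreducible curve other than a line, then $h_W(j)\geq2j+1$.
All exceptional sets in the dimension counts below are constructible.

\subsection{Lines through a point}

Let $Y=\{G=0\}$ be a smooth hypersurface of degree $d$, and $y\in Y$.
In affine coordinates centered at $y$, write $G=G_1+\dots+G_d$ with $G_j$ homogeneous of degree $j$.
The lines in $Y$ through $y$ form the scheme
\[
\cL_y=\{G_1=\dots=G_d=0\}\subset\PP^n,
\]
whose tangent space at $\ell$ is $H^0(N_{\ell/Y}(-y))$.

Let $Y'$ be a smooth hypersurface of degree at least two which is transversal to $Y$, and let $B_y\subset\PP^n$ be the closed set of lines through $y$ which are not transversal to $Y'$.
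The section of $Y'$ by the tangent hyperplane of $Y$ at $y$ is reduced, and it is smooth at $y$ if $y\in Y'$.
By Bertini's theorem, the hyperplane $\{G_1=0\}$ is therefore not contained in $B_y$.

Note also that a general hypersurface of degree $n-1$ contains no plane.
This is clear for the quadric threefold, and for $n\geq4$ it follows from $\binom{n+1}{2}>3(n-1)$.

\begin{lemma}\label{lem:lines}
Fix $Y'$, and let $Y$ be general of degree $d$, where $2\leq d\leq n-1$.
Then, for every $y\in Y$, the scheme $\cL_y$ is a reduced complete intersection of dimension $n-d$ with no component in $B_y$.
\end{lemma}

\begin{proof}
We consider only smooth $Y$ which are transversal to $Y'$ and, if $d=n-1$, contain no plane.
Fix $y\in\PP^{n+1}$.
It suffices to show that the assertion at $y$ fails in codimension greater than $n$ among the forms $G$ vanishing at $y$.

Let $2\leq j\leq d$, and fix $G_1,\dots,G_{j-1}$ such that their zero scheme $W$ is reduced, of dimension $n+1-j$, and has no component in $B_y$.
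If the corresponding statement fails after adding $G_j$, then one of the following holds.
Either $G_j$ vanishes on a component of $W$, or on an $(n-j)$-dimensional component of $(W\cap B_y)\cup{\rm Sing}\,W$, or else its divisor on the smooth locus of $W$ has a multiple component.
The first two cases involve finitely many fixed varieties.
In the last case, take an irreducible family of such forms, and differentiate the identity $G_j(x)=0$ at a general member and a general point $x$ of the moving multiple component.
As $d(G_j|_W)(x)=0$, all tangent vectors to the family vanish on this component.

In every case the codimension is at least $h_{W'}(j)$ for an irreducible variety $W'\subset W\cap\{G_j=0\}$ of dimension at least $n-j$.
For $j\leq n-2$, we have $h_{W'}(j)\geq\binom nj>n$.
For $j=n-1=d$, the variety $W'$ is not a line since $Y$ contains no plane, and so $h_{W'}(j)\geq2n-1>n$.
\end{proof}

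From now on $(G_+,G_-)$ is general.
Then Lemma \ref{lem:lines} applies to $(Y,Y')=(Y_-,Y_+)$, and for $n\geq4$ also to $(Y,Y')=(Y_+,Y_-)$.

\subsection{Bridges in $Y_-$}

\begin{lemma}\label{lem:zeros}
Let $W$ be a smooth connected projective curve, $B\subset W$ a finite set, and $r\colon W\to\PP^{n+1}$ a morphism whose image is a curve other than a line.
Put $\kappa:=\deg r^*\cO(1)$.
The forms $F$ of degree $e\geq3$ for which $r^*F$ has at most $\kappa$ simple zeros outside $B$ form a set of codimension at least $e-1$.
\end{lemma}

\begin{proof}
The condition $r^*F=0$ has codimension at least $2e+1$.
Take a general member of any other irreducible family of such forms, and let $\sum m_ix_i$ be the divisor of $r^*F$.
The multiplicities are locally constant in the family, so the tangent vectors to the family vanish on
\[
R:=\sum_{x_i\notin B}(m_i-1)x_i+\sum_{x_i\in B}m_ix_i,\qquad\deg R\geq\frac{(e-1)\kappa}{2}.
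\]
Hence the codimension is at least the number of conditions which $R$ imposes on forms of degree $e$.
This is at least the number of conditions it imposes on forms of degree $k:=\lfloor(e-1)/2\rfloor$.
The latter forms span a space of dimension at least $2k+1$ on $W$.
If $e$ is even, then $k\kappa<\deg R$, so $R$ imposes at least $2k+1=e-1$ conditions.
If $e$ is odd, then $k\kappa\leq\deg R$, so $h^0(r^*\cO(k)(-R))\leq1$ and $R$ imposes at least $2k=e-1$ conditions.
\end{proof}

Fix $y\in Y_-$.
Here $\cL_y$ is a reduced curve, and a general line of each component meets $D$ in three distinct points.
For a component $\cL'$ of $\cL_y$, let $W$ be the smooth projective model of a component, dominating $\cL'$, of
\[
\{(\ell,r)\mid\ell\in\cL',\ r\in\ell\cap D,\ r\neq y\}.
\]
The image of $r\colon W\to D$ is a curve, and it is not a line since $Y_-$ contains no plane.
Let $B\subset W$ be the finite set lying over $B_y\cup{\rm Sing}\,\cL_y$.
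Outside $B$ the map $W\to\cL_y$ is \'etale.
By \eqref{eq:free}, each simple zero of $r^*F$ outside $B$ gives a free bridge through $y$ with the single inner point $r\neq y$.

By Lemma \ref{lem:zeros} with $e=n+2$, for $F$ outside a set of codimension at least $n+1$, there are more than $\kappa$ such zeros for every component $\cL'$.
Take such an $F$.

If $y\in D$, then $y$ is an end of these bridges.
There are at least three zeros since $\kappa\geq2$, and at most two of them belong to the same line.
So we obtain two different free bridges with end $y$.

If $y\notin D$, the map $W\to\cL'\subset\PP^n$ is the composite of $r$ with the projection from $y\notin r(W)$, so it also has degree $\kappa$.
Therefore a hyperplane of $\PP^n$ which contains all our free bridges contains each $\cL'$, and hence contains $\cL_y$.
But $\cL_y$ is a reduced complete intersection of forms of degree at least two in $\PP(T_yY_-)$, so it spans this space.
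Thus the free bridges through $y$ span $T_yY_-$.

As $n+1>\dim Y_-$, a general $F$ has these properties for all $y$ simultaneously.
This proves $(c)$ and the part of $(a)$ concerning $Y_-$.

\subsection{Bridges in $Y_+$ for $n\geq4$}

Fix $y\in Y_+$.
Now $\cL_y$ is a reduced complete intersection of a quadric and a cubic in $\PP^{n-1}$.
Call a line \emph{regular} if it is a smooth point of $\cL_y$ outside $B_y$.
It then meets $D$ in $n-1$ distinct points.
Call $F$ \emph{good} if there are a regular line and $n-3$ of these points $r_1,\dots,r_{n-3}$, different from $y$, which give a non-degenerate solution of $F(r_1)=\dots=F(r_{n-3})=0$.
This condition is constructible, open, and invariant under scaling.
So the other forms constitute a closed algebraic cone.

Regular lines are dense in $\cL_y$, and $h_{\cL_y}(2)=\binom{n+1}{2}-1\geq n+1$.
Hence we can choose regular lines $\ell_0,\dots,\ell_n$ and quadric cones $Q_0,\dots,Q_n$ with vertex $y$ such that $Q_i$ vanishes on $\ell_j$ exactly when $j\neq i$.

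On $\ell_i$ choose distinct points $r_1,\dots,r_{n-3}\in D$ other than $y$.
Since $N_{\ell_i/Y_+}$ is a subbundle of $\cO(1)^{\oplus n}$, a non-zero section which vanishes at $y$ has no other zero.
So each evaluation map $H^0(N_{\ell_i/Y_+}(-y))\to T_{r_j}D$ is injective.
It follows that general linear forms $H_j$ with $H_j(r_j)=0$ give $n-3$ independent functionals $\nu\mapsto dH_j(\nu(r_j))$.
With one more general linear form $H$, put
\[
F_i:=Q_i^2\,H_1\cdots H_{n-3}\,H.
\]
This form has degree $n+2$.
It has $\ell_i$ as a non-degenerate solution, and it vanishes to second order along the other lines $\ell_j$.
Consequently every non-trivial linear combination of $F_0,\dots,F_n$ is good.

The cone of forms which are not good thus meets a linear subspace of dimension $n+1$ only at the origin, and so it has codimension at least $n+1>\dim Y_+$.
Therefore a general $F$ is good for all $y\in Y_+$.
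This proves $(b)$ and the rest of $(a)$ for $n\geq4$.

\subsection{Bridges in $Y_+$ for $n=3$}

Here $Y_+$ is a cubic threefold, $Y_-$ is a quadric, and $\cL_y$ is cut out by a conic $G_2$ and a cubic $G_3$ in the plane $\{G_1=0\}$.
A reduced isolated point of $\cL_y$ outside $B_y$ is a free bridge without inner points.
We claim that the pairs $(G_2,G_3)$ for which there is no such point have codimension at least three.
\begin{itemize}
\item The conics of rank at most one, and those with a component in $B_y$, have codimension at least three.
\item For any other smooth conic, the restriction of $G_3$ is an arbitrary binary sextic.
If it has no simple zero outside a given finite set, it has at most three moving zeros.
This has codimension at least three.
\item The remaining conics are pairs of lines, which have codimension one.
On one of the lines $G_3$ must be a binary cubic with at most one moving zero, which gives two more conditions.
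\end{itemize}
Since $\dim Y_+=3$ and $\dim D=2$, for general $G_+$ there are only finitely many points $y\in Y_+$ without such a line, and none of them is on $D$.
Moreover, $G_2$ and $G_3$ have a common component only in codimension at least five.
So only finitely many lines of $Y_+$ pass through any point.

Let $y$ be one of the exceptional points.
We find a conic through $y$.
For general $y'\in Y_+$, the line joining $y$ and $y'$ meets $Y_+$ in a third point, which lies on a line $\ell\subset Y_+$.
The plane spanned by $y$ and $\ell$ cuts out $\ell$ and a conic $C$ through $y$ and $y'$.
This conic is smooth, because chains of two lines starting from $y$ sweep out at most a surface.
Thus the smooth conics through $y$ cover a dense subset of $Y_+$.

By generic smoothness, for a general member $C$ of a covering component, $N_{C/Y_+}(-y)$ is generically generated by its sections.
It has degree zero, so it is trivial.
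Hence the family of these conics is smooth of dimension two at $C$, and its evaluation map is \'etale away from $y$.
Again by generic smoothness, $C$ meets $D$ transversally, in four points.
Choose two of them, $r_1$ and $r_2$.
For general linear forms $H_1,H_2,H$ with $H_j(r_j)=0$, the map \eqref{eq:free} for $F=H_1H_2H^3$ is an isomorphism.
Non-degenerate solutions persist, so a general quintic $F$ admits a free bridge through $y$.
As there are only finitely many exceptional points, this completes the proof of Theorem \ref{thm:bridges}.
\qed

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}

For general $G_+$, $G_-$, $F_0$, the smoothness and transversality assumptions of \S 1 hold by Bertini's theorem, and $(a)$, $(b)$, $(c)$ hold by Theorem \ref{thm:bridges}.
Hence Theorem \ref{thm:main} follows from Theorem \ref{thm:gluing}.

Now fix a small $t\neq0$ and let $F$ vary near $F_0$.
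Then the forms $G_+G_--tF$ fill an open subset of the space of all forms of degree $n+2$.
Since every Brody cylinder is the image of a Brody curve, Corollary \ref{cor:main} follows.
\qed

\begin{thebibliography}{ADGWX}

\bibitem[ADGWX]{ADGWX} S. An, Y.-H. Du, B. Guo, P.-C. Wang, and S.-Y. Xie, Oka manifolds are ubiquitous, arXiv:2610.10493.

\bibitem[A]{A} V. I. Arnol'd, Bifurcations of invariant manifolds of differential equations and normal forms in neighborhoods of elliptic curves, Funct. Anal. Appl. {\bf 10} (1976), 249--259.

\bibitem[BD]{BD} C. Bonatti and L. J. D\'iaz, Persistent nonhyperbolic transitive diffeomorphisms, Ann. of Math. {\bf 143} (1996), 357--396.

\bibitem[Br]{Br} R. Brody, Compact manifolds and hyperbolicity, Trans. Amer. Math. Soc. {\bf 235} (1978), 213--219.

\bibitem[CW]{CW} F. Campana and J. Winkelmann, Dense entire curves in rationally connected manifolds, Algebr. Geom. {\bf 10} (2023).

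\bibitem[Go]{Go} A. Gournay, Complex surfaces and interpolation on pseudo-holomorphic cylinders, preprint, 2010.

\bibitem[KU]{KU} T. Koike and T. Uehara, A gluing construction of K3 surfaces, arXiv:1903.01444.

\bibitem[KU2]{KU2} T. Koike and T. Uehara, A gluing construction of projective K3 surfaces, \'Epijournal G\'eom. Alg\'ebrique {\bf 6} (2022), Art. 12.

\bibitem[La]{La} S. Lang, Hyperbolic and Diophantine analysis, Bull. Amer. Math. Soc. {\bf 14} (1986), 159--205.

\bibitem[Le]{Le} F. Lequen, Presque toute surface K3 contient une infinit\'e d'hypersurfaces Levi-plates lin\'eaires, arXiv:2109.08097.

\bibitem[Li]{Li} J. Li, Stable morphisms to singular schemes and relative stable morphisms, J. Differential Geom. {\bf 57} (2001), 509--578.

\bibitem[MT]{MT} S. Matsuo and M. Tsukamoto, Brody curves and mean dimension, J. Amer. Math. Soc. {\bf 28} (2015), 159--182.

\bibitem[MM]{MM} S. Mori and S. Mukai, The uniruledness of the moduli space of curves of genus 11, Lecture Notes in Math. {\bf 1016}, Springer, 1983, 334--353.

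\bibitem[O1]{O1} OpenAI, Canonical ampleness of compact hyperbolic K\"ahler manifolds, preprint, 2026, \url{github.com/openai/math}.

\bibitem[O2]{O2} OpenAI, Every complex K3 surface is Oka, preprint, 2026, \url{github.com/openai/math}.

\bibitem[Siu]{Siu} Y.-T. Siu, Every Stein subvariety admits a Stein neighborhood, Invent. Math. {\bf 38} (1976), 89--100.

\bibitem[V1]{V1} C. Voisin, Intrinsic pseudovolume forms and $K$-correspondences, arXiv:math/0212110.

\bibitem[V2]{V2} C. Voisin, A geometric application of Nori's connectivity theorem, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 3} (2004), 637--656.

\bibitem[W]{W} J. Winkelmann, On Brody and entire curves, Bull. Soc. Math. France {\bf 135} (2007), 25--46.

\bibitem[XZ]{XZ} S.-Y. Xie and S. Zhao, Periods of Oka K3 surfaces are dense, arXiv:2608.24392.

\end{thebibliography}

\end{document}
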